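\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\renewcommand{\mod}[1]{\;(\operatorname{mod}\;#1)}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title{Twin configurations of prime polynomials in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every finite field of characteristic two, we show that any admissible pair of shifts is realized by two arbitrarily large configurations of irreducible polynomials. For these fields, this lowers the number of shifts in a theorem of Parshall from $54$ to the optimal value $2$. The main step is a proof of the Hardy-Littlewood twin prime asymptotic in $\F_q[t]$ for every even $q$, including $q=2$.
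\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{greentao} proved that the primes contain arbitrarily long arithmetic progressions, and Pintz \cite{pintz} showed that the same is true of the primes lying within a bounded distance of another prime. The bounded gaps in his theorem come from the work of Zhang \cite{zhang}, which was soon sharpened by Maynard \cite{maynard}, Tao and the Polymath project \cite{polymath}. None of these arguments can specify the gap. They begin with a large set of shifts and show that some two of them work, and the parity obstruction of sieve theory prevents them from beginning with only two.

The situation is similar in $\F_q[t]$, where the primes are the monic irreducible polynomials. A finite set $\mathcal{H}\subseteq\F_q[t]$ is \emph{admissible} if it misses a residue class modulo every prime, and the role of a progression is played by the \emph{$\ell$-configuration}
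\[
\mathcal{C}_\ell(f,g)=\{f+gv:\deg(v)<\ell\}.
\]
L\^e \cite{le} found such configurations in the primes, and Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{chlopt} obtained bounded gaps. Parshall \cite[Theorem 2]{parshall} proved a common generalization.

\begin{thm}[Parshall]\label{old}
For each $m\in\N$ there is $k_0(m)$, with $k_0(1)=54$, such that the following holds. If $\mathcal{H}=\{h_1,\ldots,h_k\}\subseteq\F_q[t]$ is admissible, $k\geq k_0(m)$ and $\ell\in\N$, then for infinitely many pairs $(f,g)$ with $g\neq0$, some $m+1$ of the sets $h_j+\mathcal{C}_\ell(f,g)$ consist entirely of primes.
\end{thm}

The prime tuples conjecture predicts that $k_0(m)=m+1$. For large $q$, the level of distribution obtained by Sawin \cite{sawin} allows the sieve to work with fewer shifts, but no level of distribution brings their number down to two. The parity obstruction was overcome by Sawin and Shusterman \cite{ss}, who proved the twin prime asymptotic when $q$ is odd and exceeds $685090$ times the square of the characteristic. For even $q$, Carmon \cite{carmon} treated the limit $q\to\infty$ with the degree fixed. When $q$ is small and even, twin primes have been constructed for special shifts such as constants \cite{hall,pollack}, in families far too sparse for a transference argument. We know of no earlier proof that any prescribed shift occurs infinitely often in $\F_2[t]$.

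We obtain the predicted value $k_0(1)=2$ for every even $q$.

\begin{thm}\label{headline}
Let $q$ be any power of $2$, let $\{h_1,h_2\}\subseteq\F_q[t]$ be an admissible pair, and let $\ell\in\N$. There is $c>0$ such that, for all sufficiently large $n$, there are at least $c\,q^{2n}/n^{2q^\ell}$ pairs $(f,g)$ with $g\neq0$ for which both $h_1+\mathcal{C}_\ell(f,g)$ and $h_2+\mathcal{C}_\ell(f,g)$ consist entirely of primes of degree $n$.
\end{thm}

This lower bound has the conjectured order of magnitude. Every pair is admissible when $q>2$, while in $\F_2[t]$ the condition is that $t^2+t$ divide $h_1-h_2$. Parshall deduced from Theorem \ref{old} that, if $q\geq55$, then some monomial of each degree is a gap between configurations. For even $q$, we can now name all such gaps.

\begin{cor}
Let $q$ be a power of $2$, let $\ell\in\N$, and let $h\in\F_q[t]$ be nonzero. The sets $\mathcal{C}_\ell(f,g)$ and $h+\mathcal{C}_\ell(f,g)$ both consist of primes for infinitely many $(f,g)$ with $g\neq0$ if and only if $q>2$ or $t^2+t\mid h$. In particular, $f$ and $f+t^2+t$ are both prime for infinitely many $f\in\F_2[t]$.
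\end{cor}

As in \cite{pintz,parshall}, there is a density step and a transference step, and all of the new work is in the first. In Section \ref{densitysection} we reduce the twin prime asymptotic, Theorem \ref{twins}, to a bilinear estimate for the M\"obius function, which we prove in Section \ref{bilinearsection}. The starting point there comes from Conrad, Conrad and Gross \cite{ccg} and from \cite{ss}: on certain subspaces, which we call lines, the M\"obius function is essentially periodic. The bounds used in \cite{ss} for the resulting short sums require $q$ to be large. We instead use only those lines whose period has no large prime factor, where the differencing method of Heath-Brown \cite{hb} and Graham and Ringrose \cite{gr} works over any field. Such lines are a small fraction of the whole, but a lemma on almost orthogonal vectors, of a kind going back to Konyagin \cite{konyagin} and Alon and Kahale \cite{ak}, makes this fraction sufficient. Section \ref{transsection} contains the transference step, and Section \ref{proofmain} completes the proof of Theorem \ref{headline}.

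\section{Setup}\label{setup}

Throughout, $q$ is a fixed power of $2$, the polynomial $h\neq0$ is fixed, $\eta=10^{-3}$, and $n\to\infty$. Implied constants may depend on $q$, $h$ and $\ell$. A quantity is \emph{negligible} if it is $O_C(n^{-C})$ for every $C$. We write $\A_j$ for the monic polynomials of degree $j$ and $\G_j$ for the group of all polynomials of degree less than $j$. The letter $p$ denotes a prime of $\F_q[t]$, and $f'$ is the derivative of $f$. The norm $\abs{f}=q^{\deg(f)}$ and the functions $\mu,\Lambda,\varphi$ have their usual meanings \cite{rosen}. The divisor function $\tau$ satisfies $\tau(f)\leq q^{o(n)}$ when $0\leq\deg(f)\ll n$, and $\E_{f\in\A_n}\tau(f)^C\leq n^{O_C(1)}$.

We need three standard consequences of the Riemann hypothesis for curves. Let $\chi$ be a nonprincipal character modulo $M$, where $\deg(M)\leq n$, and let $j\leq n$. First,
\begin{equation}\label{rh}
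\sum_{p\in\A_j}\chi(p)\ll nq^{j/2}.
\end{equation}
By an expansion in the characters of Hayes \cite{hayes}, this remains true if we prescribe any number of leading coefficients of $p$, as well as its class modulo a polynomial of degree at most $n$ coprime to $M$. Second, we have the Lindel\"of bounds
\begin{equation}\label{lindelof}
\sum_{f\in\A_j}\chi(f)\ll q^{j/2+o(n)},\qquad \sum_{f\in\A_j}\mu(f)\chi(f)\ll q^{j/2+o(n)},
\end{equation}
the latter of which also holds for principal $\chi$. Third, let $\psi_p=(-1)^{\Tr}$ on the field $\F_q[t]/(p)$, where $\Tr$ is the trace to $\F_2$. If $S(X)$ is a nonempty sum of $O(1)$ fractions $k_i/(X+c_i)$ over this field, with the $k_i$ nonzero and the $c_i$ distinct, then Weil's bound gives
\begin{equation}\label{weil}
\sum_{X\notin\{c_i\}}\psi_p(S(X))\ll\abs{p}^{1/2}.
\end{equation}
We also use the function field version of an estimate of Fouvry and Michel proved in \cite[Theorem 1.8]{ss}, which holds for every prime power $q$. If $M$ is squarefree, $\psi$ is an additive character modulo $M$, and $\bar f$ is the inverse of $f$ modulo $M$, then
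\begin{equation}\label{fm}
\sum_{\substack{f\in\A_j\\(f,M)=1}}\mu(f)\psi(\bar f)\ll_\epsilon\abs{M}^{3/16+\epsilon}q^{25j/32}.
\end{equation}

To keep small primes under control, set
\[
z=\lfloor n/\log^3n\rfloor,\qquad r=\lceil\log^2n\rceil,\qquad w=\lceil\log^4n\rceil.
\]
Call a polynomial \emph{rough} if it has no prime factor of degree less than $z$, and let $\rho$ be the indicator function of the rough polynomials. For large $n$ these are coprime to $h$. We approximate $\rho$ by Brun's truncation
\[
\tilde\rho(f)=\sum_{v\in\mathcal{V},\ v\mid f}\mu(v),
\]
where $\mathcal{V}$ is the set of products of at most $r$ distinct primes of degree less than $z$. Each $v\in\mathcal{V}$ has degree $o(n)$, so $\abs{\mathcal{V}}=q^{o(n)}$. Since $\tilde\rho(f)=\rho(f)$ unless $\tau(f)>2^r$, every nonzero $f$ of degree at most $n$ satisfies
\begin{equation}\label{brun}
\abs{\tilde\rho(f)-\rho(f)}\leq2^{-r}\tau(f)^2,\qquad \abs{\tilde\rho(f)}\leq\min\{\tau(f),(n+1)^r\}.
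\end{equation}
As $2^{-r}$ is negligible, H\"older's inequality lets us exchange $\rho$ and $\tilde\rho$ in any average over $f\in\A_n$ whose other factors are bounded by powers of $n\tau(f)\tau(f+h)$.

\section{The Density Argument}\label{densitysection}

Let $\nu_p=1$ if $p\mid h$ and $\nu_p=2$ otherwise. The singular series
\[
\mathfrak{S}(h)=\prod_p\left(1-\frac{\nu_p}{\abs{p}}\right)\left(1-\frac1{\abs{p}}\right)^{-2}
\]
is positive exactly when $\{0,h\}$ is admissible. The density statement we require is the Hardy-Littlewood conjecture for this pair.

\begin{thm}\label{twins}
Let $q$ be any power of $2$ and let $h\in\F_q[t]$ be nonzero. Then
\[
\abs{\{f\in\A_n: f\text{ and }f+h\text{ are prime}\}}=\left(\mathfrak{S}(h)+O\left(\frac{\log^{16}n}{n}\right)\right)\frac{q^n}{n^2}.
\]
\end{thm}

For $1\leq A,D\leq n$, a sum over $ab+h=de$ will always be taken over
\[
a\in\A_A,\qquad b\in\A_{n-A},\qquad d\in\A_D,\qquad e\in\A_{n-D}.
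\]
Define
\[
T(A,D)=q^{-n}\sum_{ab+h=de}\mu(b)\mu(e)\rho(ab)\rho(de),
\]
and note that $T(A,D)=T(D,A)$. Our first proposition collects what familiar methods say about these sums, and our second breaks the parity barrier.

\begin{prop}\label{classical}
We have the following estimates.
\begin{enumerate}
\item[(i)] The sum of $AD\,T(A,D)$ over $A,D\geq(1-\eta)n$ is $\mathfrak{S}(h)$, up to a negligible error.
\item[(ii)] If $A\geq(1/2+\eta)n$ and $D<(1-\eta)n$, then $T(A,D)$ is negligible.
\item[(iii)] If $(1/2-2\eta)n\leq D\leq A<(1/2+\eta)n$, then $T(A,D)$ is negligible.
\item[(iv)] If $A+D\leq(1-\eta)n$, then $T(A,D)\ll z^{-4}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{bilinear}
Suppose that $D\leq(1/2-\eta)n$ and $D+w\leq A\leq n/2$. Then
\[
q^{-n}\sum_{ab+h=de}\alpha(a)\beta(b)\gamma(d)\mu(e)\rho(a)\rho(e)
\]
is negligible, uniformly in $A$, $D$ and functions $\alpha,\beta,\gamma$ with values in $[-1,1]$.
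\end{prop}

\begin{proof}[Proof of Theorem \ref{twins}]
From $\Lambda(f)=\sum_{ab=f}\deg(a)\mu(b)$ we obtain
\[
q^{-n}\sum_{f\in\A_n}\Lambda(f)\Lambda(f+h)\rho(f)\rho(f+h)=\sum_{1\leq A,D\leq n}AD\,T(A,D),
\]
and proper prime powers make a negligible contribution to the left side. Proposition \ref{classical}(i) supplies the main term. By symmetry and parts (ii) and (iii), it remains to treat the terms with $D\leq A<(1/2+\eta)n$ and $D<(1/2-2\eta)n$.

If $A\geq D+w$, then $\min\{A,n-A\}$ lies between $D+w$ and $n/2$. Proposition \ref{bilinear}, with the roles of $a$ and $b$ exchanged if necessary, shows that $T(A,D)$ is negligible. There are $O(nw)$ terms with $D\leq A<D+w$, and by part (iv) they contribute $O(n^3w/z^4)=O(n^{-1}\log^{16}n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{classical}]
Write $f=ab$. In the first three parts we replace $\rho$ by $\tilde\rho$ and expand. It then suffices to fix $v_1,v_2\in\mathcal{V}$ and to estimate, with a power saving in $q^n$, the sum in which $\rho(f)\rho(f+h)$ is replaced by the conditions $v_1\mid f$ and $v_2\mid f+h$.

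(i) Here $\deg(b),\deg(e)\leq\eta n$, so the congruences on $f$ have a modulus of degree less than $n$. By the Chinese remainder theorem, the term with $\deg(b)=i$ and $\deg(e)=j$ is $(n-i)(n-j)$ times the coefficient of $X^iY^j$ in
\[
\prod_p\E_{f\bmod p}\left[(1-X^{\deg(p)}1_{p\mid f})(1-Y^{\deg(p)}1_{p\mid f+h})1_{(p,v_1)\mid f}\,1_{(p,v_2)\mid f+h}\right].
\]
Using $\prod_p(1-X^{\deg(p)}/\abs{p})=1-X$, write this as $(1-X)(1-Y)\mathcal{G}(X,Y)$. For $\abs{X},\abs{Y}\leq q^{1/4}$, the Euler factors of $\mathcal{G}$ are $1+O(\abs{p}^{-3/2})$ when $p\nmid hv_1v_2$ and $O(1)$ otherwise, so $\mathcal{G}$ is analytic and bounded by $q^{o(n)}$ there. We may therefore sum over all $i,j\geq0$, with an error $q^{-\eta n/4+o(n)}$. The completed sum is $\mathcal{G}(1,1)$. This equals $\mathfrak{S}(h)$ if $v_1=v_2=1$, and otherwise it vanishes because of the factor at any $p\mid v_1v_2$.

(ii) Fix $b$. If the conditions $[b,v_1]\mid f$ and $v_2\mid f+h$ are compatible, they say that $de\equiv c\mod{M}$, where $M=[b,v_1,v_2]$ and $g=(c,M)$ divides $hv_2$. In particular $\abs{g}=q^{o(n)}$. Fix $g_1=(d,g)$, put $g_2=g/g_1$, and write $d=g_1d_1$ and $e=g_2e_1$. We are left with $\mu(g_2)$ times the sum of $\mu(e_1)$ over those $d_1,e_1$ coprime to $g_2$ for which $d_1e_1$ lies in the reduced class $c/g$ modulo $M/g$. Detecting this class with characters and applying \eqref{lindelof} gives the bound
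\[
q^{o(n)}\left(q^{n/2}+q^{n-(n-D)/2}/\abs{b}\right).
\]
The sum of this over $b\in\A_{n-A}$ is at most $q^{n-\eta n/2+o(n)}$.

(iii) Let $V$ be the product of the primes dividing $hv_1v_2$. At the cost of a factor $q^{o(n)}$, fix the class of $f$ modulo $V$ and the divisors $b_1=(b,V)$ and $e_1=(e,V)$. We may assume that $b=b_1b_2$ and $e=e_1e_2$ are squarefree. Since $(b,e)\mid h$, the polynomials $b_2,e_2,V$ are then pairwise coprime. Fix $e_2$ and put $M=e_2V$. The conditions on $f/b_2$ say that it is a monic polynomial of given degree in a class $c\bar b_2$ modulo $M$, where $c$ does not depend on $b_2$.

The number of monic polynomials of that degree in a class $x$ modulo $M$ is a multiple of the indicator function of a coset. It is thus a linear combination of additive characters of $x$, whose coefficients have absolute values summing to
\[
\max\{1,q^n/\abs{b_2M}\}\leq q^{2\eta n+o(n)}.
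\]
Both $b_2$ and $e_2$ have degree at most $(1/2+2\eta)n$. Applying \eqref{fm} to the sum over $b_2$ and summing trivially over $e_2$, we get $O(q^{(63/64+6\eta)n})$, and $63/64+6\eta<1$.

(iv) If $a$ and $d$ are rough and $ab+h=de$, then $(a,d)=1$. Hence $f$ runs over a progression modulo $ad$ with $q^{n-A-D}\geq q^{\eta n}$ terms. By Selberg's upper bound sieve \cite{webb}, both $f$ and $f+h$ are rough for $O(q^{n-A-D}/z^2)$ of these terms. The same sieve shows that there are $O(q^A/z)$ rough $a$ and $O(q^D/z)$ rough $d$, there being none at all in degrees $1,\ldots,z-1$.
\end{proof}

\section{The Bilinear Argument}\label{bilinearsection}

Let $A$ and $D$ be as in Proposition \ref{bilinear}. Let $L$ be the largest even integer not exceeding $n-A-D$, so that $L\geq\eta n-1$, and put
\[
N=\lfloor10^{-5}n\rfloor,\qquad U=L/2-N,\qquad Z=A+L-N+1,\qquad J=10^7.
\]
Then $\eta n/2\leq Z\leq n$. In this section $u$ always ranges over the primes of degree $2U+1$. For each such $u$, the set
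\[
H_u=\{us^2:s\in\G_N\}
\]
is a subgroup of $\G_L$, and we call its cosets \emph{lines}.

The solutions of $ab+h=de$ are partitioned into \emph{blocks}. In a block, $d$ is fixed and
\[
a_y=a_0+dy,\qquad b(x)=b_0+dx,\qquad e_y(x)=\frac{a_yb(x)+h}{d}=e_y(0)+a_yx,
\]
where $y\in\G_w$ and $x\in\G_L$. Given a block, we set
\[
V_y(x)=(n+1)^{-r}\mu(e_y(x))\tilde\rho(e_y(x)),\qquad \Gamma_{y_1,y_2}(x,u)=\E_{k\in H_u}V_{y_1}(x+k)V_{y_2}(x+k).
\]
By \eqref{brun}, these take values in $[-1,1]$.

Every polynomial has a unique expression $F=F_0^2+tF_1^2$, and we write $\partial F=F_1$. The map $\partial$ is additive, $(\partial F)^2=F'$, and $\partial(G^2F)=G\,\partial F$. The behaviour of $V_y$ on the line $x+H_u$ is governed by
\[
B_y(x,u)=\partial(a_ye_y(x)u)\in\G_Z,
\]
which satisfies
\begin{equation}\label{period}
B_y(x,u)=B_y(0,u)+a_y\,\partial(xu),\qquad dB_y(x,u)^2\equiv a_y'hu\mod{a_y}.
\end{equation}

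We need a weight that detects a convenient factorization of $B_y(x,u)$. Divide the interval $[(1-2/J)Z/J,(1-1/J)Z/J]$ into $J$ disjoint intervals $I_1,\ldots,I_J$ of equal length, and let $\mathcal{M}$ be the set of products $p_1\cdots p_J$ with $\deg(p_i)\in I_i$. For nonzero $B\in\G_Z$, put
\[
\sigma(B)=\abs{\{m\in\mathcal{M}:m\mid B\}},\qquad\bar\sigma=\sum_{m\in\mathcal{M}}\frac1{\abs{m}},
\]
and let $\sigma(0)=0$. Then $\sigma(B)\ll1$, and $\bar\sigma\asymp1$ by the prime number theorem. If $m\in\mathcal{M}$ divides $B$, the cofactor $B/m$ has degree less than $2Z/J$.

\begin{defn}
A \emph{coarse progression} is a set $B_0+Q\G_j\subseteq\G_Z$ with $0\leq\deg(Q)\leq n^{2/3}$ and $j\geq Z-n^{2/3}$. For $a\in\A_A$ rough, squarefree and coprime to $d\in\A_D$, let
\[
\Delta(a,d,u)=\max_{\mathcal{B}}\left|\E\left[\sigma(B): B\in\mathcal{B},\ dB^2\equiv a'hu\mod{a}\right]-\bar\sigma\right|,
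\]
where $\mathcal{B}$ runs over the coarse progressions. We call such a pair $(a,d)$ \emph{regular} if $\E_u\Delta(a,d,u)\leq q^{-z/2}$.
\end{defn}

The congruence here defines a single class modulo $a$, because $a$ is squarefree and $q$ is even. This class meets every coarse progression, since $(a,Q)=1$ and $j\geq A$. We now state four lemmas and deduce Proposition \ref{bilinear} from them.

\begin{lem}\label{regular}
Among the coprime pairs $(a,d)\in\A_A\times\A_D$ with $a$ rough, all but $O(nq^{A+D-z/2})$ are regular.
\end{lem}

\begin{lem}\label{independent}
Suppose that $(a_y,d)$ is regular. Let $G_1,\ldots,G_k:\G_L\to[-1,1]$, where $k=O(1)$, and put $\Pi(x,u)=\prod_{i=1}^k\E_{v\in H_u}G_i(x+v)$. Then
\[
\E_{x,u}\,\Pi(x,u)\left(\sigma(B_y(x,u))-\bar\sigma\right)\ll q^{-\sqrt n/5}.
\]
\end{lem}

\begin{lem}\label{orthogonal}
Let $y_1\neq y_2$. Suppose, for $i=1,2$, that $a_{y_i}$ is rough and squarefree, that $u\nmid a_{y_i}e_{y_i}(x)$, and that $\sigma(B_{y_i}(x,u))>0$. Then $\Gamma_{y_1,y_2}(x,u)\ll q^{-cn}$ for an absolute constant $c>0$.
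\end{lem}

\begin{lem}\label{vectors}
Let $0<\delta<1$, and let $v$ and $v_y$, for $y\in Y$, be vectors of norm at most $1$ in a real inner product space. Suppose that every $K$-element subset of $Y$ contains distinct $y_1,y_2$ with $\abs{\langle v_{y_1},v_{y_2}\rangle}\leq\delta^2/2$. Then $\abs{\langle v_y,v\rangle}\geq\delta$ for fewer than $(4/\delta^2)^K$ elements $y\in Y$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{bilinear}]
We replace $\rho(e)$ by $\tilde\rho(e)$. A pair $(a,d)$ with $a$ rough occurs in $q^{n-A-D}$ solutions if it is coprime, and in none otherwise. By Lemma \ref{regular} and \eqref{brun}, we may therefore discard the pairs that are not regular. At most $q^n$ solutions have $(a,d)=1$, and this condition is constant on blocks. Fix a block, and let $Y$ be the set of $y\in\G_w$ for which $(a_y,d)$ is regular. It suffices to prove, for some fixed $c_0>0$, that
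\begin{equation}\label{goal}
q^{-w}\sum_{y\in Y}\left|\E_{x\in\G_L}\beta(b(x))V_y(x)\right|\ll q^{-c_0w},
\end{equation}
because $(n+1)^rq^{-c_0w}$ is negligible.

Fix an integer $K$ such that $K\bar\sigma\geq1+\max\sigma$ for all large $n$. Given a $K$-element set $Y_0\subseteq Y$, let $\Pi(x,u)\geq0$ be the product of $\Gamma_{y_1,y_2}(x,u)^2$ over its two-element subsets. By Lemma \ref{independent},
\[
\E_{x,u}\,\Pi(x,u)\sum_{y\in Y_0}\sigma(B_y(x,u))=K\bar\sigma\,\E_{x,u}\Pi+O(q^{-\sqrt n/5}).
\]
For each $x$, only $O(1)$ primes $u$ divide $\prod_{y\in Y_0}a_ye_y(x)$. For any other $u$, either at most one of the $\sigma(B_y(x,u))$ is nonzero, or else $\Pi(x,u)\ll q^{-cn}$ by Lemma \ref{orthogonal}. The left side is therefore at most $(\max\sigma)\,\E_{x,u}\Pi+O(q^{-\sqrt n/5})$, and our choice of $K$ gives
\[
\E_{x,u}\Pi\ll q^{-\sqrt n/5}.
\]

Put $\delta=q^{-w/(2K+1)}$. There are at most $q^{Kw}$ choices of $Y_0$. By Markov's inequality, for all but a proportion $q^{O(w)-\sqrt n/5}$ of the pairs $(x,u)$, every $Y_0$ contains distinct $y_1,y_2$ with $\abs{\Gamma_{y_1,y_2}(x,u)}\leq\delta^2/2$. For such a pair, Lemma \ref{vectors} applied to functions on the line $x+H_u$ yields
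\[
q^{-w}\sum_{y\in Y}\left|\E_{k\in H_u}\beta(b(x+k))V_y(x+k)\right|\leq\delta+q^{-w}(4/\delta^2)^K\ll\delta.
\]
Averaging over $x$ and $u$ proves \eqref{goal}.
\end{proof}

We turn to the lemmas. The hypothesis $A\leq n/2$ is important in the first of them.

\begin{proof}[Proof of Lemma \ref{regular}]
Only $O(q^{A-z})$ rough $a\in\A_A$ fail to be squarefree. By Markov's inequality it is enough to show, for each rough squarefree $a$, that
\begin{equation}\label{deltamean}
\E_{d\in\A_D}1_{(a,d)=1}\,\E_u\Delta(a,d,u)\ll nq^{-z}.
\end{equation}
Let $\mathcal{B}=B_0+Q\G_j$ be a coarse progression. For a character $\chi$ modulo $a$, put $S(\chi)=\E_{B\in\mathcal{B}}\sigma(B)\chi(B)$. The average of $\sigma$ over the part of $\mathcal{B}$ in a reduced class $c$ modulo $a$ is
\[
\frac{\abs{a}}{\varphi(a)}\sum_\chi\bar\chi(c)S(\chi).
\]
Each $m\in\mathcal{M}$ is coprime to $Q$ and has degree at most $j$, so it divides exactly a proportion $1/\abs{m}$ of $\mathcal{B}$. The element $B=0$ contributes at most $\abs{\mathcal{M}}/\abs{\mathcal{B}}\ll q^{-z}$ to the sum of these proportions. Since $a$ is rough, a proportion $O(nq^{-z})$ of $\mathcal{B}$ shares a factor with $a$, and $\abs{a}/\varphi(a)=1+O(nq^{-z})$. The principal character thus contributes $\bar\sigma+O(nq^{-z})$.

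For nonprincipal $\chi$, open $\sigma$ by writing $B=gp_1\cdots p_J$. Fix the cofactor $g$ and, for each $p_i$, its degree, its class modulo $Q$ and its leading $Z-j$ coefficients. These data determine whether $B\in\mathcal{B}$, and there are at most $q^{2Z/J+o(n)}$ ways to choose them. Applying \eqref{rh} to each $p_i$ gives
\[
S(\chi)\ll q^{-Z/2+2Z/J+o(n)}.
\]
Let $R(c)$ be the largest absolute value of the nonprincipal contribution, as $\mathcal{B}$ varies over the $q^{o(n)}$ coarse progressions. By orthogonality,
\[
\sum_cR(c)^2\ll q^{2A-Z+4Z/J+o(n)}\ll q^{A-L+2N}.
\]

Let $\lambda(c)$ count the pairs $(d,u)$ with $(du,a)=1$ and $dc^2\equiv a'hu\mod{a}$. The total number of pairs $(d,u)$ is $Xq^{o(n)}$, where
\[
X=q^{D+2U+1}\geq q^{n-A-2N}\geq q^{A-2N}.
\]
As $a'h$ is invertible modulo $a$, two pairs with the same $c$ satisfy $u_1d_2\equiv u_2d_1\mod{a}$. The divisor bound then gives
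\[
\sum_c\lambda(c)^2\leq q^{o(n)}X(1+Xq^{-A})\leq X^2q^{-A+2N+o(n)}.
\]
By Cauchy-Schwarz, $\sum_c\lambda(c)R(c)\leq Xq^{-L/2+2N+o(n)}$. This saves a power of $q^n$, as does discarding the $O(1)$ primes $u$ dividing $a$, and \eqref{deltamean} follows.
\end{proof}

The idea behind Lemma \ref{independent} is that an average along a typical line retains only the major arcs of a function.

\begin{proof}[Proof of Lemma \ref{independent}]
For a positive integer $\kappa=O(\sqrt n)$, let $\Xi_\kappa$ be the set of additive characters of $\G_L$ that are trivial on $Q^2\G_{L-6\kappa}$ for some nonzero $Q$ of degree at most $2\kappa$. Then $\abs{\Xi_\kappa}\leq q^{9\kappa}$. We claim that a character $\xi\notin\Xi_\kappa$ is trivial on $H_u$ for only a proportion $O(nq^{-\kappa})$ of the primes $u$.

The polynomials $v\in\G_{2U+2}$ such that $\xi(vs^2)=1$ for all $s\in\G_N$ form an $\F_q$-subspace $\mathcal{K}$. By the prime number theorem, the claim follows if we show that $\xi\in\Xi_\kappa$ whenever $\mathcal{K}$ has codimension at most $\kappa$. In that case, for $i=0,1$, the subspace $\mathcal{K}_i=\{g\in\G_{U+1}:t^ig^2\in\mathcal{K}\}$ also has codimension at most $\kappa$. It therefore contains elements of all but at most $\kappa$ of the degrees $0,\ldots,U$, including some $Q_i\neq0$ of degree at most $\kappa$. The character $g\mapsto\xi(t^iQ_i^2g^2)$ is trivial on $\G_N$, and on every product of an element of $\mathcal{K}_i$ with an element of $\G_{N-\kappa}$. These polynomials are closed under scalar multiplication and have every degree less than $U+N-2\kappa$, so the group they generate contains $\G_{L/2-2\kappa}$. Taking $Q=Q_0Q_1$, we see that $\xi\in\Xi_\kappa$, as required.

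The average of $G_i$ over $x+H_u$ is the sum of $\widehat{G_i}(\xi)\xi(x)$ over the characters $\xi$ trivial on $H_u$. By the claim and Parseval's identity, keeping only those $\xi\in\Xi_{\kappa_i}$ changes it by a function of $(x,u)$ with mean square $O(nq^{-\kappa_i})$. The truncated function is bounded by $q^{9\kappa_i}$. We take $\kappa_i=40^{i-1}\lceil\sqrt n\rceil$ and truncate the factors of $\Pi$ in the order $i=1,\ldots,k$. The mean absolute error at step $i$ is
\[
O\left(nq^{9(\kappa_1+\cdots+\kappa_{i-1})-\kappa_i/2}\right)=O\left(nq^{-\sqrt n/4}\right).
\]
For each $u$, what remains is a combination of $q^{O(\sqrt n)}$ characters of $x$ with coefficients at most $1$ in absolute value. Each of these is trivial on a subgroup $Q^2\G_{2j}\subseteq\G_L$, where $\deg(Q)\leq2\sum\kappa_i$ and $j=L/2-5\sum\kappa_i\geq U$.

Write $u=u_0^2+tu_1^2$. Then $\deg(u_0)\leq\deg(u_1)=U$, and $(u_0,u_1)=1$ because $u$ is prime. Since $\partial((x_0^2+tx_1^2)u)=x_0u_1+x_1u_0$, the map $x\mapsto\partial(xu)$ takes $\G_{2j}$ onto $\G_{j+U}$. By \eqref{period}, as $x$ runs over a coset of $Q^2\G_{2j}$, the polynomial $B_y(x,u)$ is uniformly distributed on a set $B_0+a_yQ\G_{j+U}$. This is exactly the part of the coarse progression $B_0+Q\G_{j+U+A}$ satisfying the congruence in \eqref{period}. The truncated product therefore contributes at most
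\[
q^{O(\sqrt n)}\,\E_u\Delta(a_y,d,u)\leq q^{O(\sqrt n)-z/2}.\qedhere
\]
\end{proof}

For Lemma \ref{orthogonal} we need an explicit formula for the M\"obius function along fourth powers. Its periodicity along such sequences in characteristic two is studied in \cite{ccg}. We derive the precise form we need from Berlekamp's discriminant \cite{berlekamp}.

\begin{lem}\label{formula}
Let $F$ and $M$ be coprime monic polynomials of degree at most $n$, with $M$ squarefree and nonconstant, and put $B=\partial(FM)$. Suppose that $\deg(F)-\deg(M)-4j\geq N/2$. Then for $s\in\G_j$,
\[
\mu(F+Ms^4)=(-1)^{P(s)}\prod_{p\mid B}\Phi_p(s),
\]
where $P:\G_j\to\F_2$ is a polynomial of degree $O(1)$ on the $\F_2$-vector space $\G_j$, and $\Phi_p(s)\in\{0,\pm1\}$ depends only on $s$ modulo the exact power of $p$ dividing $B$.

Suppose further that $p$ divides $B$ exactly once, let $\theta$ be a root of $p$, and expand $F/M=\sum_ic_i(t-\theta)^i$. Then $c_3\neq0$ and
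\[
\Phi_p(s)=\psi_p\left(\frac{c_2^3}{c_3^2(c_0+s(\theta)^4)}\right),
\]
where the right side is read as $0$ if the denominator vanishes.
\end{lem}

\begin{proof}
Since $B^2\equiv FM'\mod{M}$, the polynomial $B$ is nonzero and coprime to $M$. Put $F_s=F+Ms^4$ and $\phi=F_s/M$, and let $\phi_i$ be the $i$th Hasse derivative of $\phi$. Then $\phi_1=B^2/M^2$, and $\phi_2$, $\phi_3$ and $\phi_4+(s')^4$ are also independent of $s$. In particular, $F_s$ is squarefree exactly when it is coprime to $B$. We set $\Phi_p(s)=0$ when $p\mid F_s$.

Suppose that $F_s$ has distinct roots $x_i$. A permutation of the roots changes $\epsilon=\sum_{i<k}x_i/(x_i+x_k)$ by its number of inversions. The parity of the Frobenius permutation is therefore $\epsilon^q+\epsilon$, which is the trace from $\F_q$ to $\F_2$ of
\[
\mathcal{D}=\epsilon^2+\epsilon=\sum_{i<k}\frac{x_ix_k}{(x_i+x_k)^2}=\sum_i\sum_{k\neq i}\left(\frac{x_i^3}{(x_i+x_k)^3}+\frac{x_i^2}{(x_i+x_k)^2}\right).
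\]
Thus $\mu(F_s)=(-1)^{\deg(F)+\Tr(\mathcal{D})}$. Apply Newton's identities to the power series
\[
\frac{\phi(x_i+X)}{\phi_1(x_i)X}=\prod_{k\neq i}\left(1+\frac{X}{x_i+x_k}\right)\prod_{M(\zeta)=0}\left(1+\frac{X}{x_i+\zeta}\right)^{-1}.
\]
In characteristic two, a series $1+E_1X+E_2X^2+E_3X^3+\cdots$ has second and third power sums $E_1^2$ and $E_1^3+E_1E_2+E_3$. It follows that $\mathcal{D}$ is the sum of the residues at the $x_i$ of $\Theta\,dt/\phi$, where
\[
\Theta=t^3\left(\frac{\phi_2^3}{\phi_1^2}+\frac{\phi_2\phi_3}{\phi_1}+\phi_4\right)+t^2\frac{\phi_2^2}{\phi_1}+\phi_1\sum_{M(\zeta)=0}\frac{t^2\zeta}{(t+\zeta)^3}.
\]
The function $\Theta$ depends on $s$ only through the summand $t^3(s')^4$. By the residue theorem, $\mathcal{D}$ is also the sum of the residues at infinity and at the roots of $M$ and $B$.

At infinity and at the roots of $M$, use the expansion $1/\phi=\sum_{i\geq0}s^{4i}(M/F)^{i+1}$. At a root of $M$ the function $\Theta$ has a pole of order at most $5$. At infinity it has a pole of order $O(n)$, while $s^4M/F$ vanishes to order at least $N/2$. In either case only terms with $i=O(1)$ have a residue. Since $s^4$ and $(s')^4$ are additive in $s$, the trace of the sum of these residues is a polynomial of degree $O(1)$ in $s$. Adding $\deg(F)$ to it gives $P$.

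At a root of $B$ of multiplicity $k$, the pole of $\Theta$ has order at most $4k$ and its polar part is independent of $s$. The residue there depends only on $s^4$ modulo $p^{4k}$, hence only on $s$ modulo $p^k$. We define $\Phi_p(s)$ by applying $\psi_p$ to this residue.

Finally, suppose that $k=1$ and put $X=t-\theta$. Then $\phi=c+c_2X^2+c_3X^3+O(X^4)$, where $c=c_0+s(\theta)^4$, and $c_3\neq0$ because $\phi_1$ has a double zero. We have $\phi_1=c_3X^2+O(X^4)$, $\phi_2=c_2+c_3X+O(X^4)$ and $\phi_3=c_3+O(X^4)$, so
\[
\Theta=\frac{c_2^2}{c_3^2}\left(\frac{t^3(c_2+c_3X)}{X^4}+\frac{c_3t^2}{X^2}\right)+O(1),\qquad\frac1\phi=\frac1c+\frac{c_2X^2+c_3X^3}{c^2}+O(X^4).
\]
The residue of the product is $c_2^3/(c_3^2c)+v+v^2$, where $v=\theta c_2^2/(c_3c)$, and $\psi_p(v+v^2)=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{orthogonal}]
Write $M_i=a_{y_i}u$ and $B_i=B_{y_i}(x,u)$. Each $B_i$ is an element of $\mathcal{M}$ times a cofactor of degree less than $2Z/J$. Hence every prime power dividing $B_i$ has degree at most $3Z/J$, and at most two primes with degree in $I_1\cup\cdots\cup I_J$ divide $B_i$ more than once. We can thus choose a prime $p$ with $n\ll\deg(p)\leq Z/J$ that divides $B_1$ exactly once and $B_2$ at most once. Let $\theta$ be a root of $p$.

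Put $j=\lfloor N/4\rfloor$. The polynomial $u(s_0+s^2)^2$ is uniformly distributed in $H_u$ as $s_0$ ranges over $\G_N$ and $s$ over $\G_j$. For fixed $s_0$, let $F_i=e_{y_i}(x+us_0^2)$, so that
\[
e_{y_i}(x+u(s_0+s^2)^2)=F_i+M_is^4,\qquad\partial(F_iM_i)=B_i.
\]
Lemma \ref{formula} applies to $F_i$ and $M_i$. Indeed, $M_i$ is squarefree, $u\nmid F_i$, a common factor of $F_i$ and $a_{y_i}$ would divide $h$, and $\deg(F_i)-\deg(M_i)\geq2N-1$.

The coefficient $c_2$ of $F_1/M_1$ at $\theta$ is a constant plus $s_0'(\theta)^2$. Since $N\geq2\deg(p)$, it vanishes for a proportion $1/\abs{p}$ of the $s_0$, which we discard. Moreover,
\[
\frac{F_1}{M_1}-\frac{F_2}{M_2}=\frac{h(y_2-y_1)}{a_{y_1}a_{y_2}u},
\]
and $p$ is too large to divide the numerator. So if $p$ also divides $B_2$, the two values of $c_0$ at $\theta$ are different. In either case, the factors at $p$ multiply to $\psi_p(S(s(\theta)^4))$, where $S$ is a sum of one or two fractions as in \eqref{weil} and the value at a pole is read as $0$.

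Now expand both copies of $\tilde\rho$, which produces $q^{o(n)}$ terms, and group together the factors at the remaining primes dividing $B_1$ and $B_2$. It suffices to save a power of $q^n$ in averages of the form
\[
\Sigma=\E_{s\in\G_j}(-1)^{P(s)}\psi_p(S(s(\theta)^4))\prod_{i=1}^kg_i(s).
\]
Here $k$ and $\deg(P)$ are bounded by absolute constants, $\abs{g_i}\leq1$, and $g_i$ is periodic modulo a polynomial $Q_i$ coprime to $p$ of degree at most $6Z/J$. By adding factors equal to $1$, we may assume that $k>\deg(P)$. The subgroups $Q_i\G_{\deg(p)}$ lie in $\G_j$, since $7Z/J\leq j$, and each maps bijectively onto $\F_q[t]/(p)$.

If $\abs{g}\leq1$ and $g$ is invariant under a subgroup $H$, then Cauchy-Schwarz gives
\[
\abs{\E_sg(s)G(s)}^2\leq\E_{v\in H}\E_sG(s)G(s+v)
\]
for every real function $G$. We apply this with $H=Q_i\G_{\deg(p)}$ for $i=1,\ldots,k$ in turn. This removes all of the $g_i$, and it removes $P$ as well, because its $k$-fold differences vanish. As $s\mapsto s(\theta)^4$ is additive, we arrive at
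\[
\abs{\Sigma}^{2^k}\leq\E_{X,X_1,\ldots,X_k\in\F_q[t]/(p)}\prod_{\omega\in\{0,1\}^k}\psi_p\left(S(X+\omega_1X_1+\cdots+\omega_kX_k)\right).
\]
For all but a proportion $O(1/\abs{p})$ of $(X_1,\ldots,X_k)$, the poles in $X$ are all distinct. By \eqref{weil}, the right side is $O(\abs{p}^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vectors}]
Let $Y_1\subseteq Y$ be any set of at least $4/\delta^2$ indices with $\abs{\langle v_y,v\rangle}\geq\delta$. A suitable signed sum of the corresponding vectors has norm at least $\delta\abs{Y_1}$, so some $y_1\in Y_1$ satisfies $\sum_{y\in Y_1}\abs{\langle v_{y_1},v_y\rangle}\geq\delta^2\abs{Y_1}$. Hence $\abs{\langle v_{y_1},v_y\rangle}>\delta^2/2$ for all $y$ in a set $Y_2\subseteq Y_1\setminus\{y_1\}$ of size at least $\delta^2\abs{Y_1}/4$. If $\abs{Y_1}\geq(4/\delta^2)^K$, we can repeat this step to produce $y_1,\ldots,y_K$, and these contradict the hypothesis.
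\end{proof}

\section{The Transference Argument}\label{transsection}

With Theorem \ref{twins} in hand, the remaining argument follows \cite{greentao,le,parshall}. We give the details in a form that counts the configurations. Fix $\ell\in\N$ and let $n'$ be a large integer. For $j\in\G_\ell$ and $\omega\in\{0,1\}^{\G_\ell\setminus\{j\}}$, consider the linear form
\[
\mathcal{L}_{j,\omega}=\sum_{i\in\G_\ell\setminus\{j\}}(i-j)x_{i,\omega_i},
\]
whose variables $x_{i,0},x_{i,1}$ range independently over $\G_{n'-\ell+1}$.

\begin{defn}
A function $\nu:\G_{n'}\to[0,\infty)$ is \emph{$(\ell,\epsilon)$-pseudorandom} if, for every set of pairs $(j,\omega)$, the average of the product of the corresponding $\nu(\mathcal{L}_{j,\omega})$ is within $\epsilon$ of $1$.
\end{defn}

The next statement is the relative Szemer\'edi theorem of Conlon, Fox and Zhao \cite[Theorem 3.1]{cfz}, applied to the homomorphisms $y\mapsto jy$ from $\G_{n'-\ell+1}$ to $\G_{n'}$.

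\begin{thm}\label{relative}
Given $\ell\in\N$ and $\delta>0$, there are $c,\epsilon>0$ with the following property. If $n'$ is sufficiently large, $\nu$ is $(\ell,\epsilon)$-pseudorandom, $0\leq\phi\leq\nu$ and $\E\phi\geq\delta$, then
\[
\E_{x\in\G_{n'}}\E_{y\in\G_{n'-\ell+1}}\prod_{j\in\G_\ell}\phi(x+jy)\geq c.
\]
\end{thm}

In building a majorant for the twin primes, it is essential that $\delta$ not depend on $\epsilon$.

\begin{thm}\label{measure}
Let $\{0,h\}$ be admissible. There is $\delta>0$ such that, for every $\epsilon>0$, some fixed monic polynomial $W$ has the following property. For all large $n$, with $n'=n-\deg(W)$, there exist $f_0\in\A_n$, an $(\ell,\epsilon)$-pseudorandom $\nu$, and a function $0\leq\phi\leq\nu$ on $\G_{n'}$ such that:
\begin{enumerate}
\item[(i)] $\phi(x)=0$ unless $f_0+Wx$ and $f_0+Wx+h$ are both prime;
\item[(ii)] $\E\phi\geq\delta$;
\item[(iii)] $\phi\ll n^2$.
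\end{enumerate}
\end{thm}

\begin{proof}
Let $W$ be the product of the primes of degree less than $w_0$, where $w_0>\ell+\deg(h)$ is large and fixed. Fix a smooth $G:\R\to\R$ supported on $[-1,1]$ with $G(0)=1$, and put $c_G=\int_0^\infty G'(x)^2\,dx$. Let $R=\gamma n$, where $\gamma>0$ is small in terms of $q$ and $\ell$ only. For $f_0\in\A_n$ with $(f_0(f_0+h),W)=1$, define
\[
\Lambda_R(f)=\sum_{d\mid f}\mu(d)G\left(\frac{\deg(d)}R\right),\qquad\nu(x)=\left(\frac{R\varphi(W)}{c_G\abs{W}}\right)^2\Lambda_R(f_0+Wx)^2\Lambda_R(f_0+Wx+h)^2.
\]
Let $\phi$ equal $\nu$ at the points described in (i), and $0$ elsewhere. At those points both values of $\Lambda_R$ are $1$, which gives (iii). If $w_0$ is large, there are at most $2\mathfrak{S}(h)\varphi(W)^2/\abs{W}$ possible classes for $f_0$ modulo $W$. By Theorem \ref{twins}, one of them contains at least $\abs{W}q^n/(4\varphi(W)^2n^2)$ polynomials $f\in\A_n$ with $f$ and $f+h$ prime. This choice gives (ii) with $\delta=\gamma^2/(4c_G^2)$.

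To check pseudorandomness, consider a product of $k\leq q^\ell2^{q^\ell}$ factors $\Lambda_R^2$, evaluated at distinct expressions of the shape $f_0+W\mathcal{L}_{j,\omega}$ or $f_0+W\mathcal{L}_{j,\omega}+h$. No prime dividing $W$ divides any of these. A prime $p\nmid W$ divides each with density $1/\abs{p}$, and any two with density at most $1/\abs{p}^2$, since different forms involve different sets of variables and $p\nmid h$. For small $\gamma$, the variables are exactly equidistributed to every modulus that occurs on expanding the product.

Write $e^xG(x)=\int_\R\tilde G(\xi)e^{-i\xi x}\,d\xi$, where $\tilde G$ decreases rapidly. Give the $m$th factor two variables $\xi_m,\zeta_m$, and put $X_m=e^{-(1+i\xi_m)/R}$ and $Y_m=e^{-(1+i\zeta_m)/R}$. The average of our product is the integral, against $\prod_m\tilde G(\xi_m)\tilde G(\zeta_m)$, of
\[
\prod_{p\nmid W}\left(1-\sum_{m=1}^k\frac{X_m^{\deg(p)}+Y_m^{\deg(p)}-(X_mY_m)^{\deg(p)}}{\abs{p}}+O\left(\frac1{\abs{p}^2}\right)\right).
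\]
This Euler product equals $(1+O(q^{-w_0}))\prod_m\mathcal{Z}(X_m)\mathcal{Z}(Y_m)/\mathcal{Z}(X_mY_m)$, where
\[
\mathcal{Z}(X)=(1-X)\prod_{p\mid W}\left(1-\frac{X^{\deg(p)}}{\abs{p}}\right)^{-1}.
\]
As $n\to\infty$,
\[
\frac{R\varphi(W)}{\abs{W}}\cdot\frac{\mathcal{Z}(X_m)\mathcal{Z}(Y_m)}{\mathcal{Z}(X_mY_m)}\longrightarrow\frac{(1+i\xi_m)(1+i\zeta_m)}{2+i\xi_m+i\zeta_m},
\]
and the left side is $O_W((1+\abs{\xi_m})(1+\abs{\zeta_m}))$. The integral of the right side against $\tilde G(\xi_m)\tilde G(\zeta_m)$ is $c_G$. By dominated convergence, each average in the definition of pseudorandomness is $1+O(q^{-w_0})+o(1)$, with an implied constant independent of $w_0$. It remains only to take $w_0$ large in terms of $\epsilon$.
\end{proof}

\section{Proof of Theorem 2}\label{proofmain}

Let $h=h_2-h_1$. Take $\delta$ from Theorem \ref{measure}, then $c$ and $\epsilon$ from Theorem \ref{relative}, and finally $W$, $f_0$, $\nu$ and $\phi$ from Theorem \ref{measure}. Since $\phi\ll n^2$, Theorem \ref{relative} provides $\gg q^{2n}/n^{2q^\ell}$ pairs $(x,y)$ such that $\phi(x+jy)>0$ for every $j\in\G_\ell$. At most $q^n$ of these have $y=0$. For each of the others, put
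\[
f=f_0+Wx-h_1,\qquad g=Wy.
\]
By Theorem \ref{measure}(i), every element of $h_1+\mathcal{C}_\ell(f,g)$ and of $h_2+\mathcal{C}_\ell(f,g)$ is a prime of degree $n$. Distinct pairs $(x,y)$ give distinct pairs $(f,g)$, and Theorem \ref{headline} follows. \qed

\section{Concluding Remarks}

The full conjecture is that Theorem \ref{old} holds with $k_0(m)=m+1$ for all $m$ and $q$. We have proved it only for $m=1$ and even $q$, and we obtain no improvement in the other cases. A third prime cannot be absorbed into the coefficients of Proposition \ref{bilinear}. Characteristic two enters above all through \eqref{period}, by which the periods $B_y(x,u)$ fill out a progression modulo $a_y$. In odd characteristic the corresponding Wronskians lie in a much thinner set, and our proof of Lemma \ref{regular} does not reach $A=n/2$.

We also do not obtain an asymptotic count in Theorem \ref{headline}, or a power saving in $q^n$ in Theorem \ref{twins}. The error term in the latter comes entirely from the terms with $\abs{A-D}<w$, which we estimated without using any cancellation.

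\begin{thebibliography}{99}

\bibitem{ak} N.~Alon and N.~Kahale. Approximating the independence number via the $\vartheta$-function. \emph{Math. Programming}, 80:253--264, 1998.

\bibitem{berlekamp} E.~R. Berlekamp. An analog to the discriminant over fields of characteristic two. \emph{J. Algebra}, 38:315--317, 1976.

\bibitem{carmon} D.~Carmon. The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field in characteristic 2. \emph{Philos. Trans. Roy. Soc. A}, 373, 2015.

\bibitem{chlopt} A.~Castillo, C.~Hall, R.~J. Lemke~Oliver, P.~Pollack, and L.~Thompson. Bounded gaps between primes in number fields and function fields. \emph{Proc. Amer. Math. Soc.}, 143:2841--2856, 2015.

\bibitem{cfz} D.~Conlon, J.~Fox, and Y.~Zhao. A relative Szemer\'edi theorem. \emph{Geom. Funct. Anal.}, 25:733--762, 2015.

\bibitem{ccg} B.~Conrad, K.~Conrad, and R.~Gross. Prime specialization in genus 0. \emph{Trans. Amer. Math. Soc.}, 360:2867--2908, 2008.

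\bibitem{gr} S.~W. Graham and C.~J. Ringrose. Lower bounds for least quadratic nonresidues. In \emph{Analytic Number Theory}, Progr. Math. 85, pages 269--309. Birkh\"auser, 1990.

\bibitem{greentao} B.~Green and T.~Tao. The primes contain arbitrarily long arithmetic progressions. \emph{Ann. of Math.}, 167:481--547, 2008.

\bibitem{hall} C.~Hall. $L$-functions of twisted Legendre curves. \emph{J. Number Theory}, 119:128--147, 2006.

\bibitem{hayes} D.~R. Hayes. The distribution of irreducibles in $\mathrm{GF}[q,x]$. \emph{Trans. Amer. Math. Soc.}, 117:101--127, 1965.

\bibitem{hb} D.~R. Heath-Brown. Hybrid bounds for Dirichlet $L$-functions. \emph{Invent. Math.}, 47:149--170, 1978.

\bibitem{konyagin} S.~V. Konyagin. Systems of vectors in Euclidean space and an extremal problem for polynomials. \emph{Mat. Zametki}, 29:63--74, 1981.

\bibitem{le} T.~H. L\^e. Green-Tao theorem in function fields. \emph{Acta Arith.}, 147:129--152, 2011.

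\bibitem{maynard} J.~Maynard. Small gaps between primes. \emph{Ann. of Math.}, 181:383--413, 2015.

\bibitem{parshall} H.~Parshall. Small gaps between configurations of prime polynomials. arXiv:1503.01683, 2015.

\bibitem{pintz} J.~Pintz. Polignac numbers, conjectures of Erd\H{o}s on gaps between primes, arithmetic progressions in primes, and the bounded gap conjecture. arXiv:1305.6289, 2013.

\bibitem{pollack} P.~Pollack. An explicit approach to Hypothesis H for polynomials over a finite field. In \emph{Anatomy of Integers}, CRM Proc. Lecture Notes 46, pages 259--273. Amer. Math. Soc., 2008.

\bibitem{polymath} D.~H.~J. Polymath. Variants of the Selberg sieve, and bounded intervals containing many primes. \emph{Res. Math. Sci.}, 1, Art. 12, 2014.

\bibitem{rosen} M.~Rosen. \emph{Number Theory in Function Fields}. Graduate Texts in Mathematics 210. Springer, 2002.

\bibitem{sawin} W.~Sawin. Square-root cancellation for sums of factorization functions over squarefree progressions in $\F_q[t]$. arXiv:2102.09730, 2021.

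\bibitem{ss} W.~Sawin and M.~Shusterman. On the Chowla and twin primes conjectures over $\F_q[T]$. \emph{Ann. of Math.}, 196:457--506, 2022. Numbering as in arXiv:1808.04001.

\bibitem{webb} W.~A. Webb. Sieve methods for polynomial rings over finite fields. \emph{J. Number Theory}, 16:343--355, 1983.

\bibitem{zhang} Y.~Zhang. Bounded gaps between primes. \emph{Ann. of Math.}, 179:1121--1174, 2014.

\end{thebibliography}

\end{document}
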